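\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\simq}{\sim_{\Q}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Res}{Res}
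\title[The index of log Calabi--Yau threefolds]{The index of log Calabi--Yau threefolds in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove the index conjecture for threefolds over algebraically closed fields of large positive characteristic. If $(X,B)$ is a projective log canonical threefold pair with $qB$ integral and $K_X+B\equiv0$, then $N(K_X+B)\sim0$. Both $N$ and the characteristic bound depend only on $q$. For terminal threefolds this answers a question of Chen, Wang and Zhang outside a finite set of primes. In particular, one fixed plurigenus is nonzero for all threefolds of Kodaira dimension zero in large characteristic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Acknowledgement}
The proofs use results of X.~Jiang \cite{Jia} on threefolds of Fano type, on surfaces and on terminal singularities. Jiang gives J.~Liu credit for several of the boundedness statements among them. We also use the classification of irregular $K$-trivial threefolds by Chen, Wang and Zhang \cite{CWZ}. These inputs are stated in Subsection~\ref{pre:inputs}. Borrowed arguments are credited where they occur.

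\medskip
Take a K3 surface $S$ with an action of $\Z/66$ that is faithful on its two-form, and let the same group act freely on an elliptic curve $E$ by translations. The quotient $X$ of $S\times E$ is a smooth threefold with $K_X\equiv0$, and $66K_X$ is the first trivial multiple of $K_X$. How large can this order be once singularities and a boundary are allowed? In characteristic $p$ there is a second question. Can the order be divisible by $p$, so that the canonical cover is inseparable?

\subsection{Main results}
We work over an algebraically closed field $k$ of characteristic $p>0$. A \emph{Calabi--Yau pair} is a projective log canonical (lc) pair $(X,B)$ with $B\ge0$ rational and $K_X+B\equiv0$. Its \emph{index} is the least $N>0$ for which $N(K_X+B)$ is an integral principal divisor. The index conjecture predicts a bound for it in terms of the dimension and the denominators of $B$.

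In characteristic zero, Kawamata and Morrison proved the conjecture for terminal threefolds \cite{Kaw86,Mor}. Work of Y.~Xu and C.~Jiang completed dimension three \cite{Xu,JiaC}, and proofs in all dimensions have recently been announced \cite{OAI,HLS}. In large characteristic the conjecture is known for surfaces and for threefolds of Fano type \cite[Theorems~1.1 and~3.5]{Jia}. See \cite{Surf,CWZ26} for further results on surfaces.

\begin{theorem}[Boundedness of the index]\label{th:main}
For every integer $q>0$ there are positive integers $N(q)$ and $p_0(q)$ with the following property. Let $(X,B)$ be a Calabi--Yau threefold pair in characteristic $p>p_0(q)$, with $qB$ integral. Then
\[
 N(q)(K_X+B)\sim0 .
\]
\end{theorem}

Chen, Wang and Zhang ask whether one integer kills the canonical class of every terminal $K$-trivial threefold in positive characteristic \cite[Question~2]{CWZ}. They prove this when the irregularity is at least two. The next statement treats every irregularity.

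\begin{theorem}[Terminal threefolds]\label{th:terminal}
There are absolute positive integers $N$ and $P$ with the following property. If $X$ is a projective terminal threefold with $K_X\equiv0$ in characteristic $p>P$, then $NK_X\sim0$, the index is prime to $p$, and $0\le\chi(\cO_X)\le4$. Consequently $h^0(Y,NK_Y)=1$ for every smooth projective threefold $Y$ of Kodaira dimension zero in characteristic $p>P$.
\end{theorem}

We do not compute the characteristic bounds, and the primes below them remain open.

\paragraph{\textbf{Outline of the proofs}}
Unless $B=0$ and $X$ is canonical, a crepant model of the pair is a Mori fibre space. Section~\ref{s:mori} treats this case, following the reduction used in characteristic zero \cite{Xu,JiaC}. A horizontal component of $\floor B$ reduces the problem to a surface by taking residues. On a conic bundle we write the moduli part as an explicit linear system. On a del Pezzo fibration we bound the denominators fibre by fibre, and over an elliptic base we construct a second fibration.

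For a terminal threefold, Riemann--Roch expresses $24\chi(\cO_X)$ as a sum over the non-Gorenstein points. Over $\mathbb C$ one bounds $\chi(\cO_X)$ using Hodge symmetry and generic semipositivity of the cotangent sheaf, which can fail in characteristic $p$. If the index is prime to $p$, we replace them by a count of Witt vector Bocksteins on the canonical cover.

If a local index is divisible by $p$, duality forces Frobenius to have a large kernel on the first cohomology of a torsion divisor. This produces many exact one-forms. Bend and break on an inseparable cover shows that they come from a fibration in K3 or Enriques surfaces, and the canonical bundle formula then gives a contradiction (Proposition~\ref{pr:kernel}). The last step needs smoothness of the generic fibre, which is proved in Section~\ref{s:smooth}.

\section{Preliminaries}
The index does not change when $k$ is enlarged, so we assume that $k$ is uncountable. The words \emph{bounded} and \emph{large characteristic} refer to constants depending only on $q$. In Sections~\ref{s:smooth} and~\ref{s:terminal} the constants are absolute. We use the terminology of \cite{Kol13} and put $\irr(X)=\dim\Pic^0(X)$.

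\subsection{Pluricanonical forms and the index}
Let $\cP(X)$ be the multiplicative group of nonzero rational pluricanonical forms of all degrees $m\in\Z$, modulo $k^*$. It is torsion-free and depends only on $k(X)$. We take rational powers in $\cP(X)_\Q$. The \emph{denominator} of $\theta\in\cP(X)_\Q$ is the least $N>0$ with $\theta^N\in\cP(X)$.

If $\theta$ has degree one and $w$ is a divisorial valuation, put $A_\theta(w)=1+\ord_w\theta$, computed on a model where $w$ is a divisor. A pair with $K_X+B\simq0$ has a unique $\theta$ of degree one with $\divi\theta=-B$. Then $A_\theta$ is the log discrepancy of the pair, and the index is the denominator of $\theta$. Thus the index is unchanged by crepant birational maps. Every birational contraction is crepant for such a pair.

\subsection{Inseparable covers}
Let $X$ be a normal variety and let $k(X)^p\subset K'\subset k(X)$ be a subfield. Let $\cE$ be the saturated subsheaf of the reflexive cotangent sheaf spanned by $dK'$. If $\pi:Y\to X$ is the normalization in $K'^{1/p}$, the canonical bundle formula for the quotient by a foliation \cite[Proposition~2.10]{PW} gives
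\begin{equation}\label{eq:cover}
 K_Y\simq\pi^*\bigl(K_X-(1-1/p)\,c_1(\cE)\bigr).
\end{equation}

\begin{lemma}\label{lem:curve}
Let $C$ be a regular proper curve over a field $K=H^0(C,\cO_C)$ of characteristic $p>3$. Let $\Gamma$ be the normalization of $(C_{\bar K})_{\rm red}$. If $\deg K_C=0$, then $C$ is smooth. If $\deg K_C\ge0$ and $\Gamma\simeq\PP^1$, then the pullback of $K_C$ to $\Gamma$ has degree at least $p-3$.
\end{lemma}
\begin{proof}
By \cite[Theorem~1.1]{PW} the pullback is $K_\Gamma+(p-1)E$. Here $E\ge0$ is integral, and it is nonzero when $C$ is not smooth. Take degrees.
\end{proof}

\begin{lemma}\label{lem:conductor}
Let $K$ be separable algebraic over the function field of a curve, and let $t\in K\setminus K^p$. Let $F$ be a regular geometrically integral surface over $K$ and $w$ a prime divisor on $F$. Write $o$ for the order along $w$ of the section $dt$ of $\Omega^1_{F/k}$. Let $E$ be a prime above $w$ on the normalization of $F_{\bar K}$, with ramification index $e$. Then $p\mid eo$, and the conductor has coefficient at least $(1-1/p)eo$ along $E$.
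\end{lemma}
\begin{proof}
For $u\in\cO_{F,w}$ we have $w(u^p-t)\le o+1$. Choose $u$ maximizing $m=w(u^p-t)$. First adjoin $t^{1/p}$, which amounts to adjoining a $p$th root of $u^p-t$.

If $p\nmid m$, then $o=m-1$ and $e=p$, and the conductor has coefficient $(p-1)(m-1)$. If $p\mid m$, write $u^p-t=y^mg$ with $y$ a uniformizer. The residue of $g$ is not a $p$th power. Hence $o=m$ and $e=1$, and the coefficient is $(p-1)m/p$. Further extensions of $K$ pull back this divisor and add an effective one.
\end{proof}

\subsection{Results used in the proofs}\label{pre:inputs}
We assume $p>42$. We use the cone theorem and the minimal model program (MMP) for lc threefolds, including dlt modifications, terminalizations and the extraction of divisors \cite{HX,Bir,BW,HNT}. Abundance holds for lc threefolds \cite{BWX}, so every Calabi--Yau threefold pair has finite index. Klt threefolds have rational singularities, and their $\Q$-Cartier divisorial sheaves are Cohen--Macaulay \cite{ABL,BK}. Log canonical thresholds of threefolds satisfy the ascending chain condition (ACC), uniformly in $p$ \cite[Theorem~1.5]{Wal}. Below, DCC stands for the descending chain condition.

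\begin{enumerate}[label=\textup{(R\arabic*)},leftmargin=*]
\item\label{R:fano} In large characteristic, a Calabi--Yau threefold pair with $X$ of Fano type and $qB$ integral has bounded index \cite[Theorem~1.1]{Jia}.

\item\label{R:surface} Fix a rational DCC set $I$. In characteristic large in terms of $I$, Calabi--Yau surface pairs with coefficients in $I$ have index bounded in terms of $I$ \cite[Theorem~3.5]{Jia}.

\item\label{R:bab} Above an absolute characteristic bound, the $\epsilon$-lc Fano threefolds are fibres of a projective family of finite type over $\Z$ depending only on $\epsilon$ \cite[Theorem~1.2]{Jia}.

\item\label{R:acc} For a rational DCC set $I$ there is $\eta>0$, independent of $p$, with the following properties \cite[Lemma~3.22 and Theorem~4.7]{Jia}. Let $C$ be a boundary on $V$ with coefficients in $I$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $V$ is a $\Q$-factorial klt threefold and $(V,(1-\eta)C)$ is lc, then $(V,C)$ is lc.
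\item Let $(V,C)$ be a projective lc curve or surface pair over any field of characteristic $p$. If $(1-\eta)C\le C'\le C$ and $K_V+C'\equiv0$, then $C'=C$.
\item If $(V,C)$ is a klt Calabi--Yau pair on a threefold of Fano type, then it is $\eta$-lc.
\end{enumerate}

\item\label{R:gap} A klt threefold that is not canonical has an exceptional divisor of log discrepancy at most $12/13$ \cite[Proposition~6.11]{Jia}.

\item\label{R:restriction} Let $Y$ be a projective $\Q$-factorial threefold and $(Y,S)$ a plt pair with $S$ prime. If an integral Weil divisor $D$ is Cartier at the generic point of every curve in $S$, then $\cO_Y(D)/\cO_Y(D-S)\simeq\cO_S(D|_S)$ \cite[Lemma~3.6]{Jia}.

\item\label{R:rr} Let $X$ be a projective $\Q$-factorial terminal threefold with $K_X\equiv0$. Each non-Gorenstein point has a finite basket of integers $r\ge2$ that contains its index, and
\[
 24\chi(\cO_X)=\sum(r-r^{-1}),
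\]
summed over all baskets. This is the case $m=-1$ of \cite[Lemmas~6.3, 6.4 and~6.9]{Jia}, together with $\chi(K_X)=-\chi(\cO_X)$.

\item\label{R:dp} For $\epsilon>0$ there are an integer $r$ and a finite set of polynomials with the following property. Let $F$ be an $\epsilon$-lc del Pezzo surface over a field $K=H^0(F,\cO_F)$ of characteristic $p$. Then $F$ is geometrically integral, and $-rK_F$ is a very ample Cartier divisor whose Hilbert polynomial lies in the set. See \cite[Theorems~5.6, 5.12 and Corollary~5.8]{BM} and \cite[Theorem~2.1.2]{Kol85}.

\item\label{R:cbf} Let $(X,B)$ be a projective $\Q$-factorial dlt threefold and $f:X\to Z$ a contraction to a curve. Suppose that the geometric generic pair is lc and $K_X+B\simq f^*L$. Write $t_z$ for the lc threshold of $f^*z$. Then $t_z=1$ for almost all $z$, and \cite{Ben}
\[
 \deg L\ge\deg K_Z+\sum_z(1-t_z).
\]

\item\label{R:irregular} Let $X$ be a projective $\Q$-factorial terminal threefold with $K_X\equiv0$. Then $\irr(X)\le3$. If $\irr(X)\ge2$, then $432K_X\sim0$. If $\irr(X)=1$, then $X\simeq(A\times F)/H$. Here $A$ is an elliptic curve, $H\subset A$ is a finite subgroup scheme acting diagonally, and $F$ is a general Albanese fibre \cite[Theorem~1.1 and Corollary~1.3]{CWZ}.
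\end{enumerate}

\section{Calabi--Yau pairs on Mori fibre spaces}\label{s:mori}

\subsection{The discrepancy gap and the generic fibre}
The first lemma follows the argument of \cite[Theorem~4.7]{Jia}.

\begin{lemma}\label{lem:gap}
There is $\epsilon=\epsilon(q)\in(0,1/2]$ with the following property. Let $(X,B)$ be a Calabi--Yau threefold pair with $X$ $\Q$-factorial and klt and $qB$ integral. Let $E$ be a prime divisor over $X$ with log discrepancy $a>0$. If $(X,B)$ is klt, or if $E$ dominates the base of a contraction from $X$ to a curve, then $a\ge\epsilon$.
\end{lemma}
\begin{proof}
Take $\eta$ from \ref{R:acc} for $I=\{0,1/q,\dots,1\}$ and suppose $a<\min(\eta,1/q)$. Then $E$ is exceptional. Extract it, so that the crepant boundary becomes $B+(1-a)E$. For small $\delta>0$ run the MMP for
\[
 K+B+(1-a-\delta)E\equiv-\delta E,
\]
working over the curve in the second case. The divisor $E$ is positive on every contracted ray, so it survives. We reach a Mori fibre space $X'\to Z'$ on which its transform $E'$ is relatively ample.

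By \ref{R:acc}(i) the pair $(X',B'+E')$ is lc. If $\dim Z'>0$, then \ref{R:acc}(ii) on the generic fibre makes $E'$ vertical, which is absurd. So we are in the first case and $X'$ is Fano. If such values $a$ accumulated at zero, we could take a strictly decreasing sequence of them and adjoin the numbers $1-a$ to $I$. The new set satisfies the DCC, and \ref{R:acc}(iii) gives a contradiction.
\end{proof}

\begin{lemma}\label{lem:fibre}
Fix $\epsilon$ and $q$. Let $F$ be an $\epsilon$-lc del Pezzo surface over $K=H^0(F,\cO_F)$, where $K$ is infinite. Let $(F,B_F)$ be lc with $qB_F$ integral and $K_F+B_F\equiv0$. In large characteristic the pair $(F,B_F)_{\bar K}$ is normal and lc, and it is klt if $(F,B_F)$ is klt. The components of $B_F$ are geometrically reduced, and $(F,B_F)$ has bounded index.
\end{lemma}
\begin{proof}
Embed $F$ by \ref{R:dp}. The curve $\Supp B_F$ has bounded degree, so it lies in a hypersurface section $\Sigma$ of bounded degree. Thus $(F,\Sigma)$ is a $K$-point of a fixed Hilbert scheme of finite type over $\Z$.

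Consider an integral subscheme of this Hilbert scheme whose generic point has characteristic zero and geometrically integral fibre. Choose a log resolution of that fibre and spread it over an open subset. Now use Noetherian induction and discard finitely many primes. Each $(F,\Sigma)$ then has a resolution that is smooth over $K$, on which the exceptional locus and the preimage of $\Sigma$ lie in a geometrically simple normal crossings divisor.

The coefficients of the crepant boundary on this resolution are unchanged over $\bar K$, and normality follows from flat base change. The geometric pair has bounded index by \ref{R:surface}. Triviality of a line bundle on $F$ can be checked over $\bar K$.
\end{proof}

For the next three propositions, $(X,B)$ is a Calabi--Yau threefold pair in large characteristic, with $qB$ integral and $X$ $\Q$-factorial and klt. We are given a Mori fibre space $f:X\to Z$ with $-K_X$ relatively ample and $\dim Z>0$. If $\dim Z=1$, we assume that the generic fibre $F$ is $\epsilon(q)$-lc.

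The generic pair has bounded index. This is Lemma~\ref{lem:fibre} for a surface, and it is clear for a conic. Hence there are a bounded even $n$ and a form $\theta_1\in\cP(X)$ of degree $n$ such that $\divi\theta_1+nB$ is vertical. The form $\theta$ of $(X,B)$ is therefore
\begin{equation}\label{eq:split}
 \theta=\theta_1^{1/n}h,\qquad h\in(k(Z)^*/k^*)\otimes\Q .
\end{equation}

\subsection{Horizontal log canonical centres}

\begin{proposition}\label{pr:floor}
If $\floor B$ has a horizontal component $S$, then $(X,B)$ has bounded index.
\end{proposition}
\begin{proof}
Adjunction gives a Calabi--Yau pair on the normalization of $S$, with coefficients in a fixed DCC set. Its form is $\Res_S\theta=(\Res_S\theta_1)^{1/n}h$. By \ref{R:surface}, $h^N\in k(S)^*/k^*$ for a bounded $N$. This element lies in the algebraic closure $K'$ of $k(Z)$ in $k(S)$. Taking the norm gives $h^{N[K':k(Z)]}\in k(Z)^*/k^*$.

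The degree $[K':k(Z)]$ is at most two on a conic. On a del Pezzo surface it is at most the degree of the curve $S|_F$ in the embedding of \ref{R:dp}, which is bounded.
\end{proof}

\subsection{Conic bundles}
Over $\mathbb C$ the moduli part of a conic bundle comes from the moduli space of pointed rational curves \cite{Kaw97,PS}. We need its sections explicitly, because a general member may be singular in characteristic $p$.

\begin{proposition}\label{pr:conic}
If $\dim Z=2$ and $(X,B)$ is klt, then $(X,B)$ has bounded index.
\end{proposition}
\begin{proof}
\emph{The marked points.} Put $K=k(Z)$. The divisor $qB$ has degree $2q<p$ on the generic conic. It splits over a Galois extension $L/K$ of degree dividing $(2q)!$. Over $L$ the boundary is $\sum b_ia_i$ on $\PP^1_L$, with $0<b_i<1$ and $\sum b_i=2$. The relative form
\[
 \omega_{ij}=\dlog\frac{x-a_i}{x-a_j}
\]
is independent of the coordinate $x$. Consider the polytope of symmetric nonnegative matrices $(\lambda_{ij})$ with zero diagonal and row sums $b_i$. Only finitely many such polytopes occur. Let $\Lambda$ be its set of vertices. For $\lambda\in\Lambda$ we have $\sum_{i<j}\lambda_{ij}=1$, and $\omega_\lambda=\prod_{i<j}\omega_{ij}^{\lambda_{ij}}$ has divisor $-\sum b_ia_i$. Hence
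\[
 \theta=\omega_\lambda\wedge\sigma_\lambda
\]
for a unique $\sigma_\lambda\in\cP(L)_\Q$ of degree one.

Let $v$ be a divisorial valuation of $K$. We claim that
\begin{equation}\label{eq:alpha}
 \alpha(v):=\min_{w\mid v}\frac{A_\theta(w)}{e(w|v)}
 =\max_{\lambda\in\Lambda}A_{\sigma_\lambda}(v),
\end{equation}
and that the minimum is attained with $e(w|v)\le[L:K]$. Here $w$ runs over the divisorial valuations of $k(X)$ above $v$. The right side is computed on $L$ and divided by the ramification index. Since $L/K$ is tame, it suffices to prove the claim when $L=K$.

A wedge product of three logarithmic differentials has at most a simple pole along $w$. Thus $A_{\omega_{ij}\wedge\sigma_\lambda}(w)\ge e(w|v)A_{\sigma_\lambda}(v)$, which gives one inequality.

For the other, consider the tree spanned by the $a_i$ in the Berkovich line of $v$. Start at a branch point and move to the next branch point whenever one direction has weight greater than one. This is possible because each $b_i<1$, and the process stops. It gives a model $\PP^1$ over the valuation ring on which the marks with a common specialization have total weight at most one.

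Arrange intervals of lengths $b_i$ around a circle of length two, keeping those with a common specialization consecutive. Pairing antipodal points gives a matrix in the polytope with $\lambda_{ij}=0$ whenever $a_i$ and $a_j$ specialize together. These conditions define a face, so some vertex $\lambda$ satisfies them. Each $\omega_{ij}$ occurring in $\omega_\lambda$ has nonzero reduction on the special fibre $w$. Therefore $e(w|v)=1$ and $A_\theta(w)=A_{\sigma_\lambda}(v)$. This proves the claim.

\smallskip\noindent\emph{A pair on the base.} The geometric mean $\omega$ of the $\omega_\lambda$ has a bounded power defined over $K$. Write $\theta=\omega\wedge\sigma$ with $\sigma\in\cP(Z)_\Q$. It suffices to bound the denominator of $\sigma$.

For a bounded $n_1$, the functions $m_\lambda=(\omega_\lambda/\omega)^{n_1}$ lie in $L$ and are permuted by the Galois group. Put $d=|\Lambda|$ and $n_2=n_1d!$. Let $V\subset K$ be the $k$-span of the functions $e_j(m_\lambda)^{d!/j}$, $1\le j\le d$, where $e_j$ is the elementary symmetric polynomial. The Newton polygon gives $\min_{s\in V}v(s)=d!\min_\lambda v(m_\lambda)$. Thus \eqref{eq:alpha} reads
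\[
 \alpha(v)=A_\sigma(v)-\frac1{n_2}\min_{s\in V}v(s).
\]
Choose a resolution $Z'\to Z$ on which $V$ defines a free system $|M|$ and $B'=\sum_P(1-\alpha(P))P$ has simple normal crossings. If $M_s$ is the member given by $s\in V$, then
\[
 \divi(\sigma s^{-1/n_2})=-(B'+M_s/n_2).
\]
By Lemma~\ref{lem:gap} and the claim, the coefficients of $B'$ are at most $1-\epsilon'$, where $\epsilon'=\epsilon(q)/(2q)!$. For a prime $P$ on $Z$, the number $\alpha(P)$ is the lc threshold of $f^*P$ over its generic point. So the trace $B_Z$ of $B'$ is effective and has coefficients in a fixed DCC set.

\smallskip\noindent\emph{Multiplicities of a general member.} We show that a general $M_s$ has multiplicity at most $4n_2$ at every point. We may assume $M\not\equiv0$. On the minimal resolution $U$ of $Z$ we have $K_U+B_U+M_U/n_2\equiv0$, and $B_U\ge0$ by the negativity lemma. Hence $U$ contracts to a surface $U_0$ that is $\PP^2$ or minimal ruled. The pair $(U_0,B_0)$ is klt. Multiplicities do not increase under strict transform, so it suffices to work on $U_0$.

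On $\PP^2$ the degree of $M_0$ is at most $3n_2$. On a ruled surface with fibre $\ell$ we have $M_0\cdot\ell\le2n_2$. If this number is positive, a general member has no vertical component, and $M_0\cdot\ell$ bounds its multiplicities. Otherwise $M_0\equiv c\ell$. The cone theorem for $(U_0,B_0)$ then gives a horizontal curve of $M_0$-degree at most $4n_2$, so $c\le4n_2$.

Finally take general $s_1,\dots,s_l\in V$ with $l=\lceil8/\epsilon'\rceil$. No three of the members meet, so $\Delta'=\sum M_{s_i}/(n_2l)$ has multiplicity at most $\epsilon'$ everywhere. By convexity $(Z',B'+\Delta')$ is sub-lc. The form $\sigma(s_1\cdots s_l)^{-1/(n_2l)}$ therefore defines a Calabi--Yau pair on $Z$ with coefficients in a fixed DCC set. Its denominator is bounded by \ref{R:surface}, and hence so is that of $\sigma$.
\end{proof}

\subsection{Del Pezzo fibrations}

\begin{proposition}\label{pr:delpezzo}
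If $\dim Z=1$ and $(X,B)$ is klt, then $(X,B)$ has bounded index.
\end{proposition}
\begin{proof}
The geometric generic pair is klt by Lemma~\ref{lem:fibre}. Hence \ref{R:cbf} gives
\begin{equation}\label{eq:disc}
 0\le\sum_z(1-t_z)\le2-2g(Z).
\end{equation}

\emph{Local denominators.} With $h$ as in \eqref{eq:split}, put $\mu_z=t_z-\ord_zh$. We claim that $\mu_z$ has bounded denominator.

The fibre of $f$ over $z$ is irreducible. Take a dlt modification of $(X,B+t_zf^*z)$. If the strict transform $G$ of the fibre is not in the floor, add a small multiple of $G$ to the boundary and run the MMP over $Z$. It contracts $G$ and no other divisor. We obtain a crepant $\Q$-factorial dlt pair $(Y,B_Y)$ with the same generic fibre. Its floor is the reduced fibre over $z$, and $qB_Y$ is integral. Near that fibre, \eqref{eq:split} gives
\begin{equation}\label{eq:local}
 \divi\theta_1+nB_Y=n\mu_zf^*z .
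\end{equation}

Let $S$ be a component of the floor. The following Cartier argument is taken from \cite[Proposition~3.12 and Corollary~3.16]{Jia}. By \ref{R:surface}, $a(K_S+\Diff)\sim0$ for a bounded $a$. Each coefficient of the different is therefore one or at most $1-1/a$. At the generic point of a curve of coefficient one, $Y$ is regular. At the generic point of any other curve in $S$, every Weil divisor has Cartier index at most $a$.

So for a bounded multiple $N$ of $n$, the divisor $D=N(K_Y+B_Y)$ satisfies $\cO_Y(D)/\cO_Y(D-S)\simeq\cO_S$ by \ref{R:restriction}. Lift the generator near a point of $S$. The divisor of the lift is $\Q$-Cartier and contains no curve of $S$, so it misses $S$. Thus $D$ is Cartier along the whole fibre.

By \eqref{eq:local}, $N\mu_zf^*z$ is Cartier. The surface $F$ has a closed point of bounded degree by \ref{R:dp}. Intersecting with its closure proves the claim.

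Since $\sum_z\ord_zh=0$, the sum in \eqref{eq:disc} equals $\sum_z(1-\mu_z)$. It therefore lies in a fixed finite set. Its terms lie in a fixed DCC set by the ACC for thresholds, so they too lie in a fixed finite set. Hence $\divi h$ has bounded denominator. If $Z=\PP^1$, this bounds the denominator of $h$ and we are done.

\smallskip\noindent\emph{An elliptic base.} By \eqref{eq:disc} it remains to treat $g(Z)=1$. We construct a second fibration, as for bielliptic surfaces and in \cite{CWZ}.

Every effective $f$-ample divisor is nef. Indeed, add a small multiple of it to $B$ and apply the cone theorem. A negative ray would be spanned by a rational curve, and all rational curves are vertical. In particular $B\equiv-K_X$ is nef.

The divisor $B$ is not big. Otherwise subtracting a small multiple of a fibre would leave it nef, and $-K_X$ would be ample. The cone of curves would then be spanned by vertical curves. By abundance $B$ defines a contraction $g:X\to T$ onto a surface, and $(g,f):X\to T\times Z$ is finite.

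The generic fibre $C$ of $g$ has canonical degree zero. It is smooth of genus one by Lemma~\ref{lem:curve}, and it maps onto $Z_{k(T)}$. Its Jacobian is thus a quotient of $Z_{k(T)}$ by a finite subgroup scheme. Such subgroup schemes are defined over $k$, so the Jacobian is $A_{k(T)}$ for an elliptic curve $A$ with an isogeny $A\to Z$. Let $H$ be its kernel.

The translation action of $A$ on $C$ extends to $X$, because $X$ is the normalization of $T\times Z$ in $k(X)$. It preserves each component of $B$, since these are vertical for $g$. Hence $X\simeq(A\times F_0)/H$, where $F_0$ is the fibre over the origin. The group scheme $H$ acts faithfully on $F_0$ and preserves $B_0=B|_{F_0}$. After extension of scalars, $(F_0,B_0)$ is the geometric generic pair.

The sheaf $\cO_X(n(K_X+B))$ is pulled back from the line bundle on $Z$ given by the character of $H$ on $H^0(F_0,n(K_{F_0}+B_0))$. So the index divides $n|H|$.

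Embed $F_0$ by $|-rK_{F_0}|$. Then $H$ is a subgroup scheme of the projective linear stabilizer of $(F_0,\Supp B_0)$. This stabilizer is finite. Otherwise it contains $\mathbb G_a$ or $\mathbb G_m$, and $F_0$ is equivariantly birational to a product of $\PP^1$ and a curve. The crepant boundary on the general orbit closure would have degree two and be supported on at most two fixed points, contrary to klt. The stabilizers form a group scheme of finite type over a Hilbert scheme of finite type over $\Z$. Its finite fibres have bounded length, so $|H|$ is bounded.
\end{proof}

\subsection{Reduction to a Mori fibre space}

\begin{theorem}\label{th:uniruled}
Theorem~\ref{th:main} holds if $B\ne0$ or $X$ is not canonical.
\end{theorem}
\begin{proof}
A Mori fibre space over a point is a klt Fano threefold and is covered by \ref{R:fano}.

Suppose that $(X,B)$ is not klt. Pass to a dlt modification and run the MMP for $K_X+B-\frac12\floor B$. It ends with a Mori fibre space $X'\to Z$ on which $\floor{B'}$ is relatively ample. On the dlt model every lc place has log discrepancy at least $1/2$ for the lowered boundary, because its centre meets the simple normal crossings locus. This bound persists for $(X',0)$. If $Z$ is a curve, Lemma~\ref{lem:gap} handles the other horizontal valuations, so the generic fibre is $\epsilon(q)$-lc. Apply Proposition~\ref{pr:floor}.

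If $(X,B)$ is klt and $B\ne0$, run the $K_X$-MMP on a small $\Q$-factorialization. The resulting Mori fibre space is $\epsilon(q)$-lc by Lemma~\ref{lem:gap}. Apply Proposition~\ref{pr:conic} or~\ref{pr:delpezzo}.

Finally let $B=0$, with $X$ klt and not canonical. By \ref{R:gap} we can extract a divisor $E$ with crepant coefficient $b\ge1/13$. The $K$-MMP keeps $E$ and ends with a Mori fibre space, which is $\epsilon(1)$-lc by Lemma~\ref{lem:gap}. Let $F$ be its generic fibre and $d=\dim F$. By \ref{R:bab} and \ref{R:dp} there is a very ample $H$ on $F$ for which the integer $-K_F\cdot H^{d-1}$ is bounded. For $d=1$ this integer is two. Thus
\[
 b=\frac{-K_F\cdot H^{d-1}}{E|_F\cdot H^{d-1}}\ge\frac1{13}
\]
lies in a fixed finite set, and the previous case applies.
\end{proof}

\section{Fibrations with numerically trivial canonical class}\label{s:smooth}
The next proposition lets us apply \ref{R:cbf} and \ref{R:irregular} to terminal threefolds. Geometric rationality in the non-normal case was observed in \cite{BF}; see also \cite{CWZ26}. The divisibility of Tjurina numbers is due to Schr\"oer \cite{Sch}, and hyperbolic Cartan matrices are used in a similar way in \cite[Lemma~6.1]{Jia}.

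\begin{proposition}\label{pr:smooth}
Let $F$ be the generic fibre of a contraction from a projective terminal threefold to a curve, with $K_F\equiv0$. In large characteristic $F$ is smooth.
\end{proposition}
\begin{proof}
Terminal singularities are isolated, so $F$ is regular. It is geometrically integral because the base is a curve. Replace its ground field by the separable closure $K$, and choose $t\in K\setminus K^p$.

The zero scheme $\Sigma$ of $dt\in H^0(F,\Omega^1_{F/k})$ is the non-smooth locus, and its ideal is the Jacobian ideal. A rational point of a regular surface is smooth. So every closed point of $\Sigma$ has degree divisible by $p$, and so does the intersection number of any divisor with a curve in $\Sigma$. Let $R$ be the divisorial part of $\Sigma$.

Put $S=F_{\bar K}$ and let $\nu:\widetilde S\to S$ be the minimal resolution of its normalization. Write $K_{\widetilde S}=\nu^*K_S-D$ with $D\ge0$, and write $R$ also for its pullback. Lemma~\ref{lem:conductor} and negativity give
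\begin{equation}\label{eq:lower}
 D\ge(1-1/p)R .
\end{equation}
Each component of $D$ that is not $\nu$-exceptional lies in $R$ and has coefficient at least $p-1$.

If $D=0$, then $S$ has rational double points and $K_{\widetilde S}\equiv0$. There are at most $21$ exceptional curves, so every Tjurina number is at most $22$ \cite{Art}. It is the length of $\Sigma$ at the point, hence is divisible by $p$. Therefore $S$ is smooth. From now on assume $D\ne0$.

\smallskip\noindent\emph{The adjoint ideal.} Every $\nu$-exceptional curve is rational. Indeed, it is a purely inseparable cover of a curve obtained by blowing up closed points of the regular surface $F$. The surface $\widetilde S$ is ruled, and $D$ has degree two on a fibre of a ruling. A horizontal component of $D$ has coefficient at most two, so it is exceptional. Hence $\widetilde S$ is rational and $D\in|-K_{\widetilde S}|$.

Put $\fa=\nu_*\cO(-D)=\nu_*\omega_{\widetilde S}\otimes\omega_S^{-1}$. This is a proper ideal of $\cO_S$. It contains the Jacobian ideal, since K\"ahler two-forms pull back to regular forms. We have $H^1(S,\fa)\subset H^1(\widetilde S,K_{\widetilde S})=0$, so
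\begin{equation}\label{eq:constants}
 H^0(S,\cO_S/\fa)=\bar K .
\end{equation}
Thus $V(\fa)$ is connected. As a set it is a point if $R=0$, and it is $\Supp R$ otherwise.

Suppose that $u$ is a regular function on $F$ near $V(\fa)$ and that $u^p-t$ vanishes on this set. Then $z=u-t^{1/p}$ is nilpotent modulo $\fa$, so $z\in\fa$ by \eqref{eq:constants}. Let $w$ be a divisor on a regular model of $F$, centred in $V(\fa)$, with discrepancy $\kappa$. In the notation of Lemma~\ref{lem:conductor}, the order of $z$ along $E$ is at most $e(o+1)/p$. Every element of $\fa$ has order at least $e((1-1/p)o-\kappa)$ there. Hence
\begin{equation}\label{eq:test}
 (p-2)o\le p\kappa+1 .
\end{equation}

\smallskip\noindent\emph{The case $R=0$.} Let $x\in F$ be the point below $V(\fa)$. Its residue field is $K(t^{1/p^j})$ with $j\ge1$. Lift $t^{1/p^j}$ to $\tau\in\cO_{F,x}$ and put $u=\tau^{p^{j-1}}$. Since $dt$ vanishes at $x$, we have $u^p-t\in\fm_x^2$. In regular parameters $x_1,x_2$, the completion of $S$ has an equation $y^{p^j}=h$, where $y=\tau-t^{1/p^j}$ and $h\in(x_1,x_2)^2$ represents $u^p-t$.

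If the quadratic part of $h$ is nondegenerate, this is a singularity of type $A$. Then $\fa$ is trivial at $x$, a contradiction. Otherwise we may choose the parameters so that $u^p-t\in(x_1^2)+\fm_x^3$. The monomial valuation of weights $(3,2)$ has $\kappa=4$ and $o\ge5$. This contradicts \eqref{eq:test}.

\smallskip\noindent\emph{The negative definite case.} If $R\ne0$ has negative definite intersection matrix, the MMP for $(F,\delta R)$ with $\delta>0$ small contracts it to a canonical point $x'$ \cite{Tan}. For the fundamental cycle $Z$ we have $[\kappa(x'):K]=\chi(\cO_Z)=-Z^2/2$ by \cite{Lip}. This number is divisible by $p$. Hence $t^{1/p}\in\kappa(x')$, and it lifts to a function $u$ as above. A component of $R$ has $\kappa=0$ and $o\ge1$, again contradicting \eqref{eq:test}.

In the two remaining cases we use an upper bound for $D$. By \eqref{eq:constants} the sheaf $\cO_S/\fa$ has no nonzero subsheaf of finite length. The Jacobian ideal agrees with $\cO_S(-R)$ outside a finite set, so $\cO_S(-R)\subset\fa$. Thus
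\begin{equation}\label{eq:squeeze}
 (1-1/p)R\le D\le R .
\end{equation}

\smallskip\noindent\emph{The semidefinite case.} Suppose that the intersection matrix of $R$ is negative semidefinite and degenerate. Contract $(-1)$-curves in $\Supp D$ successively, obtaining $(S_0,D_0)$ with none left. Every component $C$ of $D_0$ has $D_0\cdot C=-K_{S_0}\cdot C\le0$. Intersecting with the isotropic cycle of full support gives equality for every $C$.

Thus $K_{S_0}^2=0$, and $S_0$ contains a $(-1)$-curve, which meets $D_0$ once. So $D_0$ is a primitive cycle of Kodaira type. Its multiplicities are at most six and its lc threshold is at least $1/6$.

Let $C\subset R$ be a component on $\widetilde S$ that is not $\nu$-exceptional. Its coefficient $D_C\ge p-1$ shows that it is contracted on $S_0$. The threshold bound gives
\[
 D_C=\ord_CD_0-A_{S_0}(C)+1\le\tfrac56\ord_CD_0+1 .
\]
With \eqref{eq:lower} this yields $\ord_CD_0\ge\lambda R_C$, where $\lambda=6(p-2)/(5p)>1$. The pullback of $D_0$ and the divisor $R$ both have degree zero on every $\nu$-exceptional curve. By negativity the pullback of $D_0$ dominates $\lambda R$. Along a component of $D_0$ we get $D\ge\lambda R$, contrary to \eqref{eq:squeeze}.

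\smallskip\noindent\emph{The indefinite case.} Choose a contraction $\widetilde S\to\mathbb F_n$. If $n\ge3$, the transform $\sigma$ of the negative section has $D\cdot\sigma=\sigma^2+2<0$. It lies in $D$ with coefficient at most two, so it is $\nu$-exceptional. Put $\Delta=D-(1-1/p)R\ge0$. Then
\[
 \sigma^2+2=\Delta\cdot\sigma\ge\Delta_\sigma\sigma^2,
\]
so $\Delta_\sigma\ge1/3$. But \eqref{eq:squeeze} gives $\Delta\le D/(p-1)$, so $\Delta_\sigma\le2/(p-1)$. Therefore $n\le2$ and $\vol(D)\le8$. By \eqref{eq:lower}, $\vol(R)\le9$.

We now show that $\vol(R)\ge\delta p$ for an absolute $\delta>0$, which is a contradiction for large $p$. It suffices to find a real divisor $0\le P\le R$ on $F$ with $P^2\ge\delta p$. For a component $R_i$ put $a_i=h^0(\cO_{R_i})$. Then $a_i$ divides every $R_i\cdot R_j$. By adjunction, $R_i^2<0$ implies $R_i^2=-2a_i$.

If some $R_i^2>0$, take $P=R_i$. If some $R_i^2=0$, take $P=R_i+R_j/2$ for a neighbouring component $R_j$, which gives $P^2\ge p/2$. Otherwise $p\mid a_i$ for all $i$, and $(-R_i\cdot R_j/a_i)$ is a generalized Cartan matrix of indefinite type. A minimal indefinite principal submatrix is hyperbolic, so it has rank at most ten \cite{Car}.

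The corresponding symmetric matrix $(R_i\cdot R_j/\sqrt{a_ia_j})$ has diagonal entries $-2$, and its other entries are square roots of nonnegative integers. If one of them is at least three, the largest eigenvalue is at least one. There are only finitely many other such matrices. So the largest eigenvalue is at least an absolute $\delta>0$. For a nonnegative unit eigenvector $(\xi_i)$, take $P=\sum\xi_i\sqrt{p/a_i}\,R_i$.
\end{proof}

\begin{lemma}\label{lem:semipositive}
Let $f:Y\to Z$ be a contraction from a normal projective threefold to a curve. If the generic fibre is smooth with numerically trivial canonical class, then $(K_Y-f^*K_Z)\cdot H^2\ge0$ for every ample $H$.
\end{lemma}
\begin{proof}
Resolve $Y$ and run the canonical MMP over $Z$, without changing the generic fibre. On the output the canonical divisor is relatively nef and is torsion on the generic fibre. By Zariski's lemma it is $\Q$-linearly equivalent to $f^*L$ for some $L$. By \ref{R:cbf}, $\deg L\ge\deg K_Z$. Comparing on a common resolution shows that $K_Y-f^*L$ is $\Q$-linearly equivalent to an effective divisor.
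\end{proof}

\section{Terminal threefolds}\label{s:terminal}

\subsection{The kernel of Frobenius}

\begin{proposition}\label{pr:kernel}
Let $X$ be a projective $\Q$-factorial terminal threefold with $K_X\equiv0$ and $\irr(X)=0$, in large characteristic. For every torsion Weil divisor $L$, the kernel of the Frobenius map
\[
 H^1(X,\cO_X(L))\longrightarrow H^1(X,\cO_X(pL))
\]
has dimension at most $14$.
\end{proposition}
\begin{proof}
\emph{A linear system from exact forms.} Restriction to the regular locus $U$ is injective on $H^1$ of a reflexive sheaf. On $U$ the cokernel of $\cO\to\mathrm{Fr}_*\cO$ is the sheaf of locally exact one-forms. Twist this sequence by $L$. If the kernel has dimension at least $15$, we obtain a space
\[
 V\subset H^0(U,\Omega^1_U(pL)),\qquad\dim V\ge15,
\]
whose elements have the form $dy$ with $y\in k(X)$.

Choose $dy_1,\dots,dy_\rho\in V$ forming a basis of the $k(X)$-span of $V$, and put $K'=k(X)^p(y_1,\dots,y_\rho)$. If $dy\in V$, then $y\in K'$, so $dy=\sum\varphi_i\,dy_i$ with $\varphi_i\in K'$. Let $W\subset K'$ be the $k$-span of all these coefficients. Then $1\in W$ and $\dim W\ge15/\rho$.

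Let $\cE$ and $\pi:Y\to X$ be as in \eqref{eq:cover}, and put $N=c_1(\cE)$. For $\varphi\in W$, the form $\varphi\,dy_1\wedge\dots\wedge dy_\rho$ is a section of $N+\rho pL$. If $\rho=3$, this divisor is numerically trivial and $\dim W=1$. Therefore $\rho\le2$ and $\dim W\ge8$.

Let $M$ be the mobile part of the linear system $W$. The MMP for a small multiple of $M$ contracts no divisor and is crepant. We may thus assume that $M$ is nef, with $X$ still terminal and $\Q$-factorial. The class $N-M$ is numerically effective.

\smallskip\noindent\emph{Rational curves.} By \eqref{eq:cover}, $-K_Y\equiv(1-1/p)\pi^*N$. Apply bend and break \cite[Theorem~II.5.8]{Kol96} to a complete intersection curve in the smooth locus of $Y$. Through a very general point there is a rational curve of $\pi^*M$-degree at most $6p/(p-1)<7$.

Every $\varphi\in W$ is a $p$th power on $Y$ and has degree less than $7$ on this curve, so it is constant there. The image $\Gamma\subset X$ of the curve is therefore contracted by the map given by $W$, and
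\begin{equation}\label{eq:short}
 M\cdot\Gamma<7 .
\end{equation}
The image of that map is a curve or a surface.

If it is a surface, choose a nonconstant $\varphi\in W$. If it is a curve, its Stein factor is $\PP^1$ because $\irr(X)=0$, and we let $\varphi$ be a coordinate on $\PP^1$. Let $S$ be the mobile part of the pencil $\langle1,\varphi\rangle$. In the first case $M-S$ is effective. In the second case $M\sim dS$ with $d\ge\dim W-1\ge7$.

The generic member of the pencil is a prime divisor on $X_{k(\varphi)}$. Let $F$ be the minimal resolution of its normalization. Adjunction gives
\begin{equation}\label{eq:adjunction}
 K_F+\Delta\equiv S|_F,\qquad\Delta\ge0 .
\end{equation}
Spread $F$ to a smooth threefold $\widehat X$, projective over an open subset of $\PP^1$, with a birational morphism to $X$. The curve $\Gamma$ lifts to a fibre. Since $X$ is terminal, $K_{\widehat X}$ is $\Q$-linearly equivalent to a positive combination of all the exceptional divisors.

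\smallskip\noindent\emph{The image is not a surface.} Otherwise choose $\psi\in W$ algebraically independent of $\varphi$. Its pencil on $F$ has mobile part at most $M|_F$. Resolve the base points by point blowups. Each blowup raises the canonical divisor by at most the amount it removes from the mobile part. On the new model, \eqref{eq:short} and \eqref{eq:adjunction} give
\[
 K_{\widehat X}\cdot\Gamma\le2M\cdot\Gamma<14 .
\]
But $\Gamma$ is now a very general reduced fibre of the Stein factorization of $(\varphi,\psi)$. Lemma~\ref{lem:curve} gives $K_{\widehat X}\cdot\Gamma\ge p-3$, a contradiction.

\smallskip\noindent\emph{The image is not a curve.} Otherwise $0\le K_{\widehat X}\cdot\Gamma\le S\cdot\Gamma<7/d\le1$. The integer $K_{\widehat X}\cdot\Gamma$ is zero, so $\Gamma$ meets no exceptional divisor. A member of the pencil over a point outside the chosen open subset pulls back to an exceptional divisor. Hence $S\cdot\Gamma=0$.

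The nef divisor $S$ is semiample by abundance, and its contraction $f$ contracts $\Gamma$. The base is not a surface, since the general fibre would be a smooth curve of genus one by Lemma~\ref{lem:curve}. So $f:X\to\PP^1$ is the pencil itself, with fibre $S$.

By Proposition~\ref{pr:smooth} the generic fibre is smooth. The general fibres are covered by rational curves, so they are K3 or Enriques surfaces. A K3 surface has no regular one-forms \cite{RS}. Passing to the K3 cover in the Enriques case, we see that every element of $V$ restricts to zero on the generic fibre. Thus $K'=k(X)^p(\varphi)$, and $Y$ is the normalized base change of $X$ by Frobenius on $\PP^1$.

Let $S'$ be the fibre of $Y\to\PP^1$, so that $\pi^*S\equiv pS'$. For an ample $H$ on $Y$, \eqref{eq:cover} gives
\[
 K_Y\cdot H^2\le-(p-1)d\,S'\cdot H^2 .
\]
The generic fibre of $Y$ is smooth with numerically trivial canonical class. Lemma~\ref{lem:semipositive} gives $K_Y\cdot H^2\ge-2S'\cdot H^2$, which is a contradiction.
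\end{proof}

\subsection{Irregular threefolds and tame covers}
The next proposition answers \cite[Question~3]{CWZ} for terminal threefolds in large characteristic.

\begin{proposition}\label{pr:irregular}
In large characteristic, the index of a projective $\Q$-factorial terminal threefold with $K_X\equiv0$ and $\irr(X)>0$ divides an absolute integer $N_1$.
\end{proposition}
\begin{proof}
By \ref{R:irregular} we may assume $X=(A\times F)/H$. The surface $F$ is smooth by Proposition~\ref{pr:smooth}, so $12K_F\sim0$. The line bundle $\omega_X^{12}$ is given by the character of $H$ on $H^0(F,12K_F)$.

The identity component of the automorphism scheme of $F$ is an abelian variety, since $p>3$. So the infinitesimal part of $H$ acts trivially on this line. The \'etale $p$-part has no nontrivial character. Let $H'$ be the part of order prime to $p$. The quotient $F/H'$ with its branch divisor is a Calabi--Yau pair with standard coefficients. By \ref{R:surface}, a bounded multiple of $K_F$ has a nonzero $H'$-invariant section. This bounds the order of the character.
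\end{proof}

For a projective terminal threefold $X$, let $B^2(X)\subset H^2(X,\cO_X)$ be the union of the images of the Bockstein maps $H^1(X,W_r\cO_X)\to H^2(X,\cO_X)$. These are the connecting maps of the Witt vector sequences
\[
 0\longrightarrow\cO_X\longrightarrow W_{r+1}\cO_X\longrightarrow W_r\cO_X\longrightarrow0 .
\]
The dimension of $B^2(X)$ is the codimension in $H^1(X,\cO_X)$ of the classes that lift to every $W_r\cO_X$ \cite{Ser}. These classes form the tangent space of the reduced Picard scheme \cite[Lecture~27]{Mum}. Since the singularities are rational, one may compute on a resolution. Thus
\begin{equation}\label{eq:bockstein}
 \dim H^2(X,\cO_X)/B^2(X)=h^2(\cO_X)-h^1(\cO_X)+\irr(X).
\end{equation}

\begin{lemma}\label{lem:chi}
Let $X$ be a projective terminal threefold with $K_X\equiv0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\irr(X)=0$ and $K_X\not\sim0$, then $\chi(\cO_X)\ge1$.
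\item If the index is prime to $p$, then $\chi(\cO_X)\le4$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), $h^3(\cO_X)=h^0(K_X)=0$, and the right side of \eqref{eq:bockstein} is nonnegative.

For (ii), let $Y\to X$ be the canonical cover. It is tame and \'etale in codimension one, so $Y$ is terminal, and $K_Y\sim0$. Duality gives $h^1(\cO_Y)=h^2(\cO_Y)$. By \eqref{eq:bockstein}, the space $H^2(Y,\cO_Y)/B^2(Y)$ has dimension $\irr(Y)$. This is at most three, by \ref{R:irregular} on a small $\Q$-factorialization.

Averaging over the Galois group makes $W_r\cO_X$ a direct summand of the pushforward of $W_r\cO_Y$, compatibly with the Witt vector sequences. Hence $H^2(X,\cO_X)/B^2(X)$ embeds in $H^2(Y,\cO_Y)/B^2(Y)$. So $h^2(\cO_X)-h^1(\cO_X)\le3$, and $\chi(\cO_X)\le4$.
\end{proof}

\subsection{Boundedness of the index}

\begin{proposition}\label{pr:tame}
In large characteristic, the index of a projective terminal threefold with $K_X\equiv0$ is prime to $p$.
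\end{proposition}
\begin{proof}
Suppose it is divisible by $p$. Take the tame cyclic cover that removes the prime-to-$p$ part of the index, followed by a small $\Q$-factorialization. We may thus assume that $X$ is $\Q$-factorial and terminal and that its index is a positive power of $p$. For $p>N_1$, Proposition~\ref{pr:irregular} gives $\irr(X)=0$.

Put $\chi=\chi(\cO_X)$. By Lemma~\ref{lem:chi}(i) and \ref{R:rr}, $X$ is not Gorenstein. The Cartier index of $K_X$ is therefore $p^a$ with $a\ge1$, and \ref{R:rr} gives
\[
 \chi\ge(p^a-1)/24 .
\]
Let $\mathcal M$ be the finite group of line bundles generated by $p^aK_X$. Choose $M\in\mathcal M$ for which $h=h^1(M)$ is maximal. Since $M$ is numerically trivial, $\chi(M)=\chi$ and $h^0(M)\le1$. Duality gives
\[
 h^1(K_X-M)=h^2(M)\ge\chi+h-1 .
\]
The divisor $p^a(K_X-M)$ belongs to $\mathcal M$, so its first cohomology has dimension at most $h$. The composite of the $a$ Frobenius maps
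\[
 H^1(K_X-M)\longrightarrow H^1(p(K_X-M))\longrightarrow\cdots\longrightarrow H^1(p^a(K_X-M))
\]
thus has a kernel of dimension at least $\chi-1$. One of these maps has a kernel of dimension at least
\[
 \frac{\chi-1}{a}\ge\frac{p^a-25}{24a}\ge\frac{p-25}{24}.
\]
For large $p$ this contradicts Proposition~\ref{pr:kernel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:terminal}]
A small $\Q$-factorialization changes neither the index $m$ nor $\chi(\cO_X)$. By Proposition~\ref{pr:tame}, $p\nmid m$. Lemma~\ref{lem:chi}(ii) and \ref{R:rr} give $0\le\chi(\cO_X)\le4$. If $\irr(X)>0$, apply Proposition~\ref{pr:irregular}.

Suppose that $\irr(X)=0$ and $m>1$. Then $\chi(\cO_X)\ge1$ by Lemma~\ref{lem:chi}(i). By \ref{R:rr} every local index is at most $96$, so the Cartier index $r$ of $K_X$ is bounded. The line bundle $\cO_X(rK_X)$ defines a connected \'etale cover $X'\to X$ of degree $m/r$. Lemma~\ref{lem:chi}(ii) applies to $X'$ and gives
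\[
 m/r\le(m/r)\chi(\cO_X)=\chi(\cO_{X'})\le4 .
\]
Thus $m$ is bounded. Take for $N$ a common multiple of its possible values.

A smooth projective threefold of Kodaira dimension zero has a terminal minimal model $X$ with the same plurigenera. By abundance $K_X\equiv0$, so $h^0(X,NK_X)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $B\ne0$ or $X$ is not canonical, apply Theorem~\ref{th:uniruled}. Otherwise $X$ has a crepant terminalization, which has the same index, and Theorem~\ref{th:terminal} applies. Take the larger of the two characteristic bounds and a common multiple of the possible indices.
\end{proof}

\end{document}
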